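\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\fA}{\mathfrak A}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Kt}{K^{\mathrm{top}}}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Fred}{Fred}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\fib}{fib}
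\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\title{A Riemann-Roch theorem for sheaves of topological vector spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Feigin, Losev and Shoikhet, Engeli and Felder, and Ramadoss showed that the supertrace of a holomorphic differential operator on sheaf cohomology is the integral of a locally defined class. Their arguments, like the usual proofs of Riemann-Roch theorems, use a ring of functions or of differential operators.\\

This note shows that no such ring is needed. Every sheaf of nuclear Fr\'echet spaces that satisfies the hypotheses of the Cartan-Serre finiteness theorem, on any second countable, finite dimensional, locally compact space, has a canonical class in integral K-homology. This class commutes with direct images under all proper \emph{continuous} maps. It computes the index of the sheaf twisted by any family of local systems. For an elliptic complex it is the Atiyah-Kasparov class, which is therefore determined by the complex of solution sheaves. As an application, we prove a Riemann-Roch formula for every coherent $\cD$-module on a compact complex manifold, without assuming a good filtration. We also show that supertraces of continuous endomorphisms of these sheaves are integrals of local classes.
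\end{abstract}

\section*{Introduction}

Let $X$ be a locally compact space. A \emph{nuclear sheaf} on $X$ is a sheaf $F$ of complex vector spaces such that each $F(U)$ is a nuclear Fr\'echet space and the restriction maps are continuous. Morphisms of nuclear sheaves are continuous, and complexes of nuclear sheaves are bounded. We call a nuclear sheaf $F$ a \emph{Cartan-Serre sheaf} if
\begin{itemize}
\item[(CS1)] the restriction $F(V)\to F(U)$ is a compact operator whenever $U\Subset V$, and
\item[(CS2)] $X$ has a basis of open sets, closed under finite intersections, on which $F$ has no higher cohomology.
\end{itemize}
These are the two properties of a coherent analytic sheaf from which [CaSe] deduce that its cohomology on a compact space is finite dimensional. They mention no differentiable structure on $X$ and no functions acting on $F$.\\

The classical theorems computing the Euler characteristic need much more. The index theorem [AS] needs a symbol. The Riemann-Roch theorems of [BFM] and [Lev] for singular spaces need a module structure over holomorphic functions. The theorem of [SS] and [BNT] for $\cD$-modules is stated for modules with a good filtration. The same is true of results on traces. For a holomorphic vector bundle, [FLS] constructed a functional on the Hochschild homology of its differential operators and conjectured that it is integration. The resulting formula for supertraces was proved in [EnFe]. In [Ram], Ramadoss treated the conjecture in general by moving a Hochschild cycle supported in a disc from one manifold to another. This raises the question of what makes the index local in the first place.\\

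The answer given in this note is that (CS1) and (CS2) suffice. We introduce a stable category of \emph{Fredholm sheaves}, defined by a local condition, which contains all Cartan-Serre sheaves and all elliptic complexes. To each Fredholm sheaf $F$ we attach a class $[F]$ in the locally finite K-homology group $KU_0^{\mathrm{lf}}(X)$. It is additive, it commutes with restriction to open sets, and
$$ f_*[F]=[\mathrm Rf_*F] $$
for every proper continuous map $f$. On a point it is the Euler characteristic (Theorem 1).\\

The class $[F]$ plays the role of the Todd class. Let $X$ and $Y$ be finite polyhedra, let $F$ be a Cartan-Serre sheaf on $X$, and put $\tau(F)=\ch[F]\in H_{\mathrm{ev}}(X,\mathbb Q)$. A continuous family $(L_y)_{y\in Y}$ of local systems on $X$ defines a vector bundle $\mathbf L$ on $X\times Y$. The complexes $\RG(X,F\otimes L_y)$ then have an index in $KU^0(Y)$, whose Chern character is a slant product:
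\begin{equation}\label{hrr}
\ch(\mathrm{index})=\ch(\mathbf L)/\tau(F).
\end{equation}
We prove this integrally, for local systems over any unital $C^*$-algebra (Theorem 2).\\

For an elliptic complex on a closed manifold, $[F]$ is the Atiyah-Kasparov class (Theorem 3). Hence every K-homology class of a finite polyhedron is the class of a Fredholm sheaf. For any coherent right $\cD$-module $M$ on a compact complex manifold $X$, we define algebraically a class $\sigma(M)\in KU^0(X)$ and prove that
$$ \chi(X,M\otimes^L_{\cD}\cO)=\int_X \ch\sigma(M)\cdot\td_X $$
(Theorem 4). No good filtration is assumed, and $M$ may have no nonzero coherent $\cO$-submodule at all. Finally, replacing K-theory by Hochschild homology expresses supertraces as integrals of local classes and gives a Lefschetz theorem for arbitrary continuous maps (Theorem 5).\\

\textbf{Convention:} A \emph{space} is second countable, locally compact, Hausdorff and of finite covering dimension. Derived categories are stable $\infty$-categories, and $D(R)$ is that of right $R$-modules. The letter $K$ denotes nonconnective algebraic K-theory, $KU$ the periodic topological K-theory spectrum, and $\Sph$ the sphere spectrum.\\

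\textbf{Outline of this note.} Section 1 explains the method and its debts to earlier work. Section 2 states the results we quote and proves two lemmas on modules over operator algebras. Section 3 constructs $[F]$ and proves the five theorems.

\section{Three remarks.}

\textbf{Remark 1.} A K-homology class is usually built by twisting with vector bundles. This is impossible here, since functions do not act on $F$. One can, however, tensor $F$ with any sheaf $G$. By a theorem of Efimov, the algebraic K-theory of the category of all sheaves on $X$ is a cohomology theory of $X$. So the functor $G\mapsto\RG_c(X,G\otimes F)$ defines a homology class as soon as it acts on K-theory, and the Cartan-Serre hypotheses ensure that it does. We record the topology of $F(U)$ algebraically, by viewing the continuous maps from a Hilbert space to $F(U)$ as a module over the bounded operators. The locality that drives [Ram] then becomes naturality under open inclusions. No result of [Ram] is used.\\

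\textbf{Remark 2.} The main input is Efimov's theorem [Ef1]. The dual relation between cosheaves and Borel-Moore homology is developed in [Ef2, Section 11]. Describing nuclear spaces as modules over an operator ideal is an idea of Clausen and Scholze (see the account in [Jin]). They also prove Grothendieck-Riemann-Roch for compact complex manifolds by functional analysis and Hochschild homology [ClSc]. The K-homology class of an elliptic operator is due to Atiyah and Kasparov (see [HR]), and its sheaf-like nature is studied in [RS]. The localized index of [CM] is a cohomological precursor of our class. For elliptic operators, Theorem 2 is due to Lusztig [Lus] and to Mishchenko and Fomenko [MF]. For coherent analytic sheaves, a K-homology class covariant for holomorphic maps was constructed by Levy [Lev], so Corollary 1 is only a new proof. Theorem 5 follows the pattern of the Lefschetz-Verdier formula, which [Gui] extended to elliptic pairs. We have not found in the literature the theorems below for sheaves with no module structure, or Theorem 4 for modules without a good filtration.\\

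\textbf{Remark 3.} We do not refine $[F]$ to a class on the cotangent bundle, so the microlocal statements of [SS] and [BNT] are not covered. Also, Theorem 5 concerns ordinary Hochschild chains. We make no claim about the completed complex used in [Ram].

\section{Background material}

\subsection{K-theory and traces of categories of sheaves}

Let $\Shv(X)$ be the category of sheaves of spectra on $X$. As $X$ is finite dimensional, equivalences of sheaves are detected on stalks [Lur1, 7.2.1.12 and 7.2.3.6]. For a ring $R$, Verdier duality [Lur2, 5.5.5.1] says that
$$ F\longmapsto\Phi_F=\RG_c(X,-\otimes F) $$
identifies sheaves with values in $D(R)$ with colimit preserving functors $\Shv(X)\to D(R)$. Such a functor is the same thing as the cosheaf $U\mapsto\RG_c(U,F)$. A colimit preserving functor is \emph{strongly continuous} if its right adjoint also preserves colimits. Examples are $j_!$ for an open inclusion $j$, $f^*$ for a proper map $f$, and extension of scalars.\\

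{\it Fact 1} ([Ef1, Theorem 0.1], [Ef2]): $K$ extends to a lax monoidal functor on dualizable stable categories and strongly continuous functors, with $K(D(R))=K(R)$. In particular, if $\mathcal F$ is the small stable category of strongly continuous functors $\cC\to\cC'$, evaluation gives a natural map $K(\mathcal F)\to\Map(K(\cC),K(\cC'))$.\\

{\it Fact 2} ([Ef1, Theorem 0.2]): $\Shv(X)$ is dualizable and $K(\Shv(X))\simeq\Gamma_c(X,K(\Sph))$, naturally for open inclusions and proper maps. The unit of $K(\Sph)$ thus gives a natural map $\Gamma_c(X,\Sph)\to K(\Shv(X))$.\\

{\it Fact 3} (see [CT]): For unital Banach algebras $A$ there is a natural comparison map $K(A)\to\Kt(A)$ to periodic topological K-theory, compatible with products.\\

We put $\KK(X)=\Map(\Gamma_c(X,\Sph),KU)$ and $KU^{\mathrm{lf}}_0(X)=\pi_0\KK(X)$. The spectra $\KK(U)$ form a sheaf of $KU$-modules on $X$, and $\KK$ is covariant for proper maps. For a finite polyhedron, $\pi_0\KK(X)$ is ordinary K-homology, by Spanier-Whitehead duality. The class of a Fredholm module over $C(X)$ is then its index map $\Gamma(X,KU)\to KU$, restricted along the unit $\Gamma(X,\Sph)\to\Gamma(X,KU)$.\\

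{\it Fact 4} ([BZN], [HSS]): A colimit preserving endofunctor $T$ of a $\C$-linear dualizable category has a trace $\Tr(T)\in D(\C)$, which is multiplicative under tensor products. A strongly continuous functor $\Phi$ with a transformation $\Phi T\to T'\Phi$ induces a map $\Tr(T)\to\Tr(T')$, functorially. The trace of the identity of $D(R)$ is the Hochschild complex $C_\bullet(R)$. On sheaves of complexes of vector spaces on $X$, the trace of a functor is $\RG_c$ of the restriction of its kernel to the diagonal. For kernels that are constant sheaves on graphs, the maps on traces induced by $j_!$ and by proper pullback are extension by zero and pullback.

\subsection{Nuclear spaces as modules}

Let $H=\ell^2$, and let $B$ be its algebra of bounded operators. Let $\mathcal L^1\subset\cK$ be the trace class and compact operators, and put $Q=B/\cK$. Fix a projection $e\in B$ of rank one. For a Fr\'echet space $V$, let $V^H$ be the right $B$-module of continuous linear maps $H\to V$. Then $V^He=V$. If $V$ is a separable Hilbert space, then $V^H$ is a direct summand of $B$. If $F$ is a sheaf of Fr\'echet spaces, then $F^H(U)=F(U)^H$ is a sheaf, by the closed graph theorem.

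\begin{lem}
1. If $V$ is a nuclear Fr\'echet space, then $V^H$ is flat and $V^H=V^H\mathcal L^1$. Hence $V^H\otimes_B^LB/J=0$ for $J=\mathcal L^1$ and $J=\cK$.\\
2. The functor $(-)^H$ preserves exact sequences of nuclear Fr\'echet spaces. It also preserves sequences of nuclear sheaves that are exact as sequences of sheaves.
\end{lem}

\begin{proof}
Since $H^r\simeq H$, a finitely generated submodule of $V^H$ has a single generator $u$. The annihilator of $u$ is $pB$, where $p$ projects onto $\ker u$. So $uB$ is projective, and $V^H$ is flat. A nuclear Fr\'echet space is dual nuclear [Pie, Chapter 4]. Thus every bounded set lies in a bounded Hilbert disc, and each such disc lies in a larger one for which the inclusion of the associated Hilbert spaces is of trace class. Applied to the image of the unit ball, this gives $u=u't$ with $u'\in V^H$ and $t\in\mathcal L^1$. This proves part 1.

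In particular $u=\sum\lambda_n\langle-,h_n\rangle v_n$ with $\sum|\lambda_n|<\infty$, $\|h_n\|\le1$ and $v_n\to0$. Null sequences lift along continuous surjections of Fr\'echet spaces. So $u$ lifts along any such surjection onto $V$. Kernels are closed, hence nuclear, and the first assertion of part 2 follows.

Let $F'\xrightarrow{d}F\to F''$ be exact. Let $U$ be a neighbourhood of $x$, and put $Z=\ker(F(U)\to F''(U))$. Choose a neighbourhood basis $U_n\subset U$ of $x$, and form the Fr\'echet spaces
$$ Z_n=\{(z,s)\in Z\times F'(U_n): ds=z|_{U_n}\}. $$
Their images cover $Z$. By Baire's theorem and the open mapping theorem, some $Z_n\to Z$ is onto. Every element of $Z^H$ lifts to $Z_n^H$, and so comes from $F'^H$ on $U_n$.
\end{proof}

Let $\fA$ be a unital $C^*$-algebra and $H_\fA$ the standard Hilbert module, which is a completion of $H\otimes\fA$. Let $B_\fA$ be its algebra of adjointable operators, $\cK_\fA=\cK\otimes\fA$ the ideal of compact ones, and $Q_\fA$ the quotient. The algebras $B$ and $\fA$ are commuting subalgebras of $B_\fA$. We have $B_\fA e=H_\fA$ and $eB_\fA e=\fA$.

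\begin{lem}
The functor $P\mapsto Pe$ is an equivalence from perfect complexes $P$ over $B_\fA$ with $P\otimes^L_{B_\fA}Q_\fA=0$ to perfect complexes over $\fA$. Its inverse is $-\otimes_\fA eB_\fA$.
\end{lem}

\begin{proof}
It suffices to show that such a $P$ lies in the thick subcategory generated by $eB_\fA$. Represent $P$ by a bounded complex of finitely generated projective modules with top term $P^n$. The last differential $d$ is onto modulo $\cK_\fA$. So $dh=1-k$ on $P^n$ for some $h$ and some compact $k$. Write $k=ts+k'$, where $\|k'\|<1$ and $ts$ factors through $(eB_\fA)^r$. Then $dh+ts$ is invertible, so
$$ (d,t):P^{n-1}\oplus(eB_\fA)^r\to P^n $$
is split surjective. If $P$ has one term, it is a summand of $(eB_\fA)^r[-n]$. Otherwise the cone of $t:(eB_\fA)^r[-n]\to P$ is equivalent to a shorter complex, and we conclude by induction.
\end{proof}

By Fact 3 there is a map
\begin{equation}\label{comp}
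\fib\big(K(B_\fA)\to K(Q_\fA)\big)\longrightarrow\Kt(\cK_\fA)=\Kt(\fA).
\end{equation}
It takes the class of a complex $P$ as in Lemma 2 to the class of $Pe$.

\section{The Riemann-Roch theorem for sheaves.}

Call a tower $P_1\leftarrow P_2\leftarrow\cdots$ in $D(B)$ \emph{small} if $\colim_n\RHom_B(P_n,-)$ commutes with direct sums. This holds when each transition map factors through a perfect complex. Smallness depends only on the pro-object defined by the tower. It passes to fibres of maps of towers and to retracts.\\

\textbf{Definition:} A sheaf $F$ on $X$ with values in $D(B)$ is \emph{Fredholm} if for every $x\in X$,
\begin{itemize}
\item[(F1)] $F_x\otimes^L_BQ=0$, and
\item[(F2)] the tower $\RG_c(U_n,F)$ is small, where $U_n$ is a decreasing neighbourhood basis of $x$.
\end{itemize}
The \emph{underlying complex} of $F$ is $Fe$. A complex $F$ of nuclear sheaves is called Fredholm if $F^H$ is.\\

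Fredholm sheaves form a thick subcategory $\Fred(X)$, and membership is a local condition. For complexes of nuclear sheaves, (F1) is automatic by Lemma 1. By the same lemma, $(-)^H$ preserves their quasiisomorphisms and turns short exact sequences into exact triangles. Passing to the underlying complex commutes with derived direct images, since $Fe$ is a direct summand of $F$.

\begin{prop}
Every Cartan-Serre sheaf $F$ is Fredholm.
\end{prop}

\begin{proof}
{\it Step 1: $F^H$ is acyclic on the basis in (CS2).} For a countable cover of a basic open set by basic open sets, the augmented \v Cech complex of $F$ is an exact complex of nuclear Fr\'echet spaces. By Lemma 1, that of $F^H$ is exact too. Such covers are cofinal, so Cartan's criterion gives the claim.\\

{\it Step 2: If $U\Subset V$, then $\RG(V,F^H)\to\RG(U,F^H)$ factors through a perfect complex.} Choose finitely many basic open sets $A_i'\Subset A_i\subset V$ such that the $A'_i$ cover $\overline U$. Let $g:C\to C'$ be the restriction map between the alternating \v Cech complexes of $F$ for $(A_i)$ and $(A'_i)$. By Step 1, our map factors through $g^H$. Each $g^j$ is compact by (CS1).

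The topology of a nuclear space is defined by Hilbert seminorms. By descending induction on $j$, choose a continuous Hilbert seminorm $p_j$ on $C^j$ such that $p_{j+1}\circ d\le p_j$ and $g^j$ is bounded on the unit ball of $p_j$. The separated completions form a bounded complex $\widehat C$ of separable Hilbert spaces. Since the $C'^j$ are complete, $g$ factors through $\widehat C$. The complex $\widehat C^H$ is perfect.\\

{\it Step 3:} Fix $x$. Choose a basis of compact neighbourhoods $Z_n$ of $x$ with $Z_{n+1}\subset Z_n^\circ$, and open sets $Z_1\subset V_1\Subset V_2\Subset\cdots$. Then $V_n\setminus Z_n\Subset V_{n+1}\setminus Z_{n+1}$. By Step 2, the towers $\RG(V_n,F^H)$ and $\RG(V_n\setminus Z_n,F^H)$ are small. The fibre of the restriction map between them is $\RG_{Z_n}(X,F^H)$, which is therefore small. It is interleaved with the tower $\RG_c(Z_n^\circ,F^H)$. This proves (F2).
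\end{proof}

Let $E$ be a smooth vector bundle on a manifold and $s$ an integer. Let $W_s(E)$ be the sheaf $U\mapsto H^s_{\mathrm{loc}}(U,E)^H$, where $H^s$ denotes Sobolev sections. It is a module over smooth functions, hence soft. Writing $H^s_Z$ for the Hilbert space of sections supported in a compact set $Z$, we get
\begin{equation}\label{sob}
\RG_c(U,W_s(E))=\bigcup_{Z\subset U}(H^s_Z)^H.
\end{equation}
For $U\Subset V$, the extension map factors through $(H^s_{\overline U})^H$. So $W_s(E)$ satisfies (F2).

An \emph{elliptic complex} $(E^\bullet,d)$ is a bounded complex of differential operators whose principal symbols form an exact sequence off the zero section. Its smooth sections form a complex of nuclear sheaves. Choose integers $s_j$ such that $d^j$ has order $s_j-s_{j+1}$, and put $W^j=W_{s_j}(E^j)$.

\begin{prop}
The inclusion $(E^\bullet)^H\to W^\bullet$ is a quasiisomorphism. Hence every elliptic complex is Fredholm.
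\end{prop}

\begin{proof}
On each open set $U$ there is a properly supported pseudodifferential parametrix $h$, with $dh+hd=1-r$ and $r$ smoothing [AB, Section 6]. It acts on the compactly supported sections of both complexes and contracts their quotient. So the inclusion is an equivalence on every $\RG_c(U,-)$, and hence an equivalence. The source satisfies (F1) and the target satisfies (F2).
\end{proof}

\subsection{The class of a Fredholm sheaf.}

The right adjoint of $\Phi_F$ sends $N\in D(B)$ to the sheaf $U\mapsto\RHom_B(\RG_c(U,F),N)$. Looking at stalks, we see that (F2) holds exactly when $\Phi_F$ is strongly continuous. Condition (F1) holds exactly when $\Phi_F\otimes^L_BQ=0$.

Let $\cB(X)$ and $\cQ(X)$ be the categories of strongly continuous functors from $\Shv(X)$ to $D(B)$ and to $D(Q)$. We have just seen that $\Fred(X)$ is the kernel of $\cB(X)\to\cQ(X)$. Put
$$ R(X)=\fib\big(K\cB(X)\to K\cQ(X)\big). $$
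Facts 1 and 2, together with \eqref{comp} for $\fA=\C$, give maps
\begin{equation}\label{main}
K\Fred(X)\to R(X)\to\Map\big(\Gamma_c(X,\Sph),\fib(K(B)\to K(Q))\big)\to\KK(X).
\end{equation}
These are natural for precomposition with $j_!$, where $j$ is an open inclusion, and with $f^*$, where $f$ is proper. In particular they are maps of presheaves of spectra on $X$. We define $[F]\in KU_0^{\mathrm{lf}}(X)$ to be the image of $F$. For a Fredholm complex of nuclear sheaves we write $[F]=[F^H]$.

\begin{thm}
Let $F$ be a Fredholm sheaf on a space $X$, for instance one given by a Cartan-Serre sheaf.\\
1. The class $[F]$ is additive in exact triangles and commutes with restriction to open subsets.\\
2. If $f:X\to Y$ is a proper continuous map, then $\mathrm Rf_*F$ is Fredholm and
$$ f_*[F]=[\mathrm Rf_*F]\in KU_0^{\mathrm{lf}}(Y). $$
3. If $X$ is compact, the underlying complex has finite dimensional total cohomology. Its Euler characteristic is the image of $[F]$ in $KU_0(\mathrm{pt})=\mathbb Z$.
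\end{thm}

\begin{proof}
Additivity holds because the class factors through $K_0\Fred(X)$. For $j:U\to X$ open we have $\Phi_{F|_U}=\Phi_F\circ j_!$. For $f$ proper, the projection formula gives $\Phi_{\mathrm Rf_*F}=\Phi_F\circ f^*$. This functor is strongly continuous and vanishes over $Q$. Parts 1 and 2 now follow from the naturality of \eqref{main}. A Fredholm sheaf on a point is a perfect complex over $B$ that vanishes over $Q$. So part 3 follows from part 2 and Lemma 2.
\end{proof}

A coherent sheaf on a complex space is a Cartan-Serre sheaf, with the Stein open sets as basis. Theorem 1 thus contains a Riemann-Roch theorem for singular spaces (compare [Lev]).

\begin{cor}
Let $f:X\to Y$ be a holomorphic map of compact complex spaces, and let $G$ be coherent on $X$. Then $f_*[G]=\sum_i(-1)^i[R^if_*G]$.
\end{cor}

\begin{proof}
Fix a finite Stein cover of $X$. Let $C(V)$ be the alternating \v Cech complex of $G$ for the induced cover of $f^{-1}(V)$. Then $C$ is a complex of nuclear sheaves on $Y$. For $V$ Stein the induced cover is Stein, so $C^H\simeq\mathrm Rf_*(G^H)$ by Step 1 of Proposition 1.

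Let $Z^i\subset C^i$ be the cycles. We claim that $Z^i\to R^if_*G$ is continuous. The target is coherent by Grauert's theorem. On a small Stein set $V$, choose $r$ cycles that generate it. Then $C^{i-1}(V)\oplus\cO(V)^r\to Z^i(V)$ is onto, hence open, and its composite to $R^if_*G(V)$ is continuous. This proves the claim. The sheaves of boundaries are therefore nuclear sheaves too. By Lemma 1, the cohomology sheaves of $C^H$ are the $(R^if_*G)^H$. Now apply Theorem 1.
\end{proof}

\subsection{The Hirzebruch formula.}

Let $\fA$ be a unital $C^*$-algebra, and let $L$ be a local system of finitely generated projective right $\fA$-modules on $X$. For a nuclear sheaf $F$, let $F\widehat\otimes\fA$ be the sheaf associated with $U\mapsto F(U)\widehat\otimes\fA$. Put $F\widehat\otimes L=L\otimes_\fA(F\widehat\otimes\fA)$.

If $X$ is compact, the flat bundle attached to $L$ has a class $[L]$ in
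$$ K_0(C(X,\fA))=\pi_0\big(\Gamma(X,\Sph)\otimes\Kt(\fA)\big). $$
It pairs with a map $\Gamma(X,\Sph)\to KU$ to give an element of $K_0(\fA)$.

\begin{thm}
Let $X$ be compact. Let $F$ be a Cartan-Serre sheaf, or any Fredholm complex of nuclear sheaves. Then $\RG(X,F\widehat\otimes L)$ is a perfect complex of $\fA$-modules, and
$$ [\RG(X,F\widehat\otimes L)]=\langle[F],[L]\rangle\in K_0(\fA). $$
\end{thm}

\begin{proof}
{\it Step 1:} Let $V$ be a nuclear Fr\'echet space. We claim that
$$ V^H\otimes_BH_\fA\to V\widehat\otimes\fA,\qquad u\otimes\xi\mapsto(u\otimes1)\xi, $$
is bijective. It is well defined because $V$ is nuclear and the norm of $H_\fA$ dominates the injective tensor norm.

An element of the target has the form $\sum\lambda_n^2\,v_n\otimes a_n$, with $(\lambda_n)\in\ell^2$ and with $v_n$ and $a_n$ bounded. Let $(\epsilon_n)$ be the standard basis of $H$. Our element is the image of $u\otimes\xi$, where $u(\epsilon_n)=\lambda_nv_n$ and $\xi=\sum\lambda_n\epsilon_n\otimes a_n$. So the map is onto.

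By the proof of Lemma 1, every element of the source can be written $u\otimes\xi$ with $p\xi=0$, where $p$ projects onto $\ker u$. Suppose $(u\otimes1)\xi=0$. For each continuous functional $\phi$ on $\fA$, the vector $(1\otimes\phi)\xi$ lies both in $\ker u$ and in its orthogonal complement. Hence $\xi=0$.\\

{\it Step 2:} Put $F_L=L\otimes_\fA(F^H\otimes_BB_\fA)$. By flatness this tensor product is also the derived one. By Step 1, $F_Le=F\widehat\otimes L$. Locally, $F_L$ is a summand of a finite sum of copies of $F^H\otimes_BB_\fA$. So it satisfies (F1) and (F2) with $B_\fA,Q_\fA$ in place of $B,Q$.

The construction \eqref{main} now gives a class of $F_L$ in $\pi_0\KK_\fA(X)$, where $\KK_\fA(U)=\Map(\Gamma_c(U,\Sph),\Kt(\fA))$. As in Theorem 1, Lemma 2 shows that $\RG(X,F\widehat\otimes L)$ is perfect. It also shows that the class of this complex is the value of the class of $F_L$ on $1\in\pi_0\Gamma(X,\Sph)$.\\

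{\it Step 3:} The functor $L\mapsto F_L$ is additive and is defined on every open set $U$. The presheaf sending $U$ to the K-theory of the additive category of these local systems has stalks $K(\fA)$. Its sheafification is therefore the constant sheaf $K(\fA)_X$, and we get a map of sheaves $K(\fA)_X\to\KK_\fA$.

A map out of a constant sheaf is determined by its adjoint $K(\fA)\to\KK_\fA(X)$, which involves only constant local systems. For a constant $L$, the functor $\Phi_{F_L}$ is $\Phi_{F^H}$ followed by the external product with $L$. Since the comparison map respects products, our map of sheaves is the composite
$$ K(\fA)_X\to\Kt(\fA)_X\xrightarrow{\ \cap[F]\ }\KK_\fA. $$
The first arrow takes a local system to the class of its flat bundle, since that construction is also local and agrees with it on constant local systems. Evaluating on $L$ proves the theorem.
\end{proof}

Taking $\fA=C(Y)$ gives \eqref{hrr}. Taking $\fA=\C$ gives $\chi(X,F\otimes L)=r\chi(X,F)$ for $L$ of rank $r$, because $[L]-r$ is a torsion class. In particular, the Euler characteristic of every Cartan-Serre sheaf is multiplicative under finite coverings. When $X$ is a torus and $Y$ is the dual torus, \eqref{hrr} determines every component of $\tau(F)$ from the twisted cohomology of $F$.

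\subsection{Comparison with elliptic operators.}

Let $U$ be an open subset of a smooth manifold $X$, and fix integers $s_0,\dots,s_n$. Let $\cE(U)$ be the additive category of sequences of vector bundles $E^0,\dots,E^n$ with symbols $\sigma^j$, homogeneous of degree $s_j-s_{j+1}$, that form an exact sequence on $T^*U\setminus0$. Its morphisms are the bundle maps commuting with the symbols. Let $\cE^d(U)$ be the category of elliptic complexes of these orders, with bundle maps commuting with $d$ as morphisms.

\begin{prop}
There is a map $a:K\cE(U)\to\KK(U)$, natural in $U$, with the following properties.\\
1. Its composite with $K\cE^d(U)\to K\cE(U)$ agrees, naturally in $U$, with the map given by $E^\bullet\mapsto(E^\bullet)^H$ and \eqref{main}.\\
2. If $U=X$ is closed, $a$ takes a symbol sequence to its Atiyah-Kasparov class.
\end{prop}

\begin{proof}
{\it Step 1: Symbols act modulo compact operators.} Let $\overline W_s(E)\in\cQ(U)$ be the image of $W_s(E)\in\cB(U)$. The module \eqref{sob} is flat. So the cosheaf $\overline W_s(E)$ is concentrated in degree zero, and its value is the quotient of \eqref{sob} by the compact maps.

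Let $\sigma$ be a symbol of degree $s-s'$ from $E$ to $E'$. Choose a properly supported pseudodifferential operator $T$ with this principal symbol. For $u\in(H^s_Z)^H$ with $Z\subset V$, choose $\rho\in C_c^\infty(V)$ equal to $1$ near $Z$. By pseudolocality and Rellich's lemma, the class of $\rho Tu$ modulo compact maps is independent of $\rho$ and $T$. This defines a morphism $\overline W_s(E)\to\overline W_{s'}(E')$, compatibly with sums and composition of symbols.

An object of $\cE(U)$ thus gives objects $W^j$ of $\cB(U)$ and a differential on their images $\overline W^j$. An exact symbol sequence has a contraction $h$ by homogeneous symbols, with $h^2=0$. So the complex $\overline W^\bullet$ is contractible.\\

{\it Step 2: Construction of $a$.} For a stable category $\cC$, put $\Gr\cC=\cC^{n+1}$, and let $\Fil\cC$ be the category of objects with a filtration of $n+1$ steps. Let $\Fil^0\cC$ consist of those whose total object is zero. By the additivity theorem, $K\Fil\cC\to K\Gr\cC$ is an equivalence. Filter complexes by degree. Step 1 gives an additive functor
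$$ \cE\to\Gr\cB\times_{\Gr\cQ}\Fil^0\cQ, $$
where $U$ is omitted from the notation. We define $a$ as the composite
\begin{align*}
K\cE&\to K\Gr\cB\times_{K\Gr\cQ}K\Fil^0\cQ\\
&\simeq K\Fil\cB\times_{K\Fil\cQ}K\Fil^0\cQ\to R\to\KK.
\end{align*}
The map to $R$ takes total objects. On $\cE^d$, the complex $W^\bullet$ lifts our functor to $\Fil\cB\times_{\Fil\cQ}\Fil^0\cQ$. Its total object is naturally $(E^\bullet)^H$, by Proposition 2. This proves part 1.\\

{\it Step 3: Reduction to two terms.} Let $U=X$ be closed. The class in $\pi_0R$ of a symbol sequence consists of the point $[W^{\mathrm{ev}}]-[W^{\mathrm{odd}}]$ of $K\cB$ and a path from $[\overline W^{\mathrm{ev}}]$ to $[\overline W^{\mathrm{odd}}]$ in $K\cQ$. The path depends naturally on the acyclic complex $\overline W^\bullet$. The isomorphism $\sigma+h:\overline W^{\mathrm{ev}}\to\overline W^{\mathrm{odd}}$ gives a second path.

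The idempotents $\sigma h$ split $\overline W^\bullet$ into $n$ complexes of the form $Z_j\xrightarrow{1}Z_j$. Both paths therefore come from the product of $n$ copies of the category of finite spectra, through the exact functor sending the $j$-th sphere to $Z_j$. They differ by the image of an element of $K_1(\Sph)^n$. The group $K_1(\Sph)=\mathbb Z/2$ is generated by the Hopf element $\eta$, which acts as zero on the $KU$-module $\KK(X)$. So we may use the second path.\\

{\it Step 4: The Fredholm module.} Let $A=C^\infty(X)$, and let $\lambda:\Shv(X)\to D(A)$ be given by the cosheaf $V\mapsto C_c^\infty(V)$. For $V'\Subset V$, the inclusion $C_c^\infty(V')\to C_c^\infty(V)$ factors through $A$, using a cutoff function. So these modules are flat and $\lambda$ is strongly continuous. Moreover
$$ \Phi_{W^j}=\lambda(-)\otimes_AW^j(X). $$
Let $T$ be a pseudodifferential operator with symbol $\sigma+h$, from the sum of the even Sobolev spaces $H^{s_j}(X,E^j)$ to the sum of the odd ones. It induces an isomorphism of $(A,Q)$-bimodules, and this induces the isomorphism of Step 3. Our class is thus the composite
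$$ \Gamma(X,\Sph)\to K(A)\to\fib(K(B)\to K(Q))\to KU, $$
whose middle arrow is given by the Fredholm module $T$.

This Fredholm module is a finitely generated projective module over $B\times_QB$ with an action of $A$. For large $r$, the action extends continuously to the Banach algebra $C^r(X)$. By Fact 3, the map $K(A)\to KU$ factors through the index map of $T$ on $\Kt(C^r(X))=\Gamma(X,KU)$.

It remains to see that $\Gamma(X,\Sph)\to K(A)\to\Gamma(X,KU)$ is the unit. The functor $\lambda$ is compatible with the analogous functors $\Shv(Z)\to D(C(Z))$ for all compact $Z\subset X$. So this map comes from a map of sheaves $\Sph_X\to KU_X$. Such a map is determined by the image of $1$, which is the class of the trivial line bundle.
\end{proof}

\begin{thm}
For an elliptic complex $E^\bullet$ on a closed manifold, $[E^\bullet]$ is its Atiyah-Kasparov class. Every element of $KU_0(X)$, for $X$ a finite polyhedron, is the class of a Fredholm complex of nuclear sheaves.
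\end{thm}

\begin{proof}
The first assertion follows from the two parts of Proposition 3. By [BHS], every element of $KU_0(X)$ is $f_*[D]$, where $D$ is a twisted Dirac operator on a closed manifold and $f$ is continuous. View $D$ as a two-term complex of soft sheaves. Its direct image is a complex of nuclear sheaves, and has class $f_*[D]$ by Theorem 1.
\end{proof}

\begin{cor}
Let $P$ and $P'$ be elliptic differential operators on closed manifolds $X$ and $X'$. Let $f:X\to X'$ be a homeomorphism such that $f_*\ker P\simeq\ker P'$ as sheaves of Fr\'echet spaces. Then $f_*[P]=[P']$ in $KU_0(X')$.
\end{cor}

\begin{proof}
Elliptic operators are locally solvable, so each two-term complex is quasiisomorphic to its kernel sheaf. Apply Theorems 1 and 3.
\end{proof}

\subsection{Coherent $\cD$-modules without good filtrations.}

Let $X$ be a compact complex manifold and $\cD$ its sheaf of holomorphic differential operators. Let $M$ be a bounded complex of right $\cD$-modules with coherent cohomology. Locally, $M$ is quasiisomorphic to a bounded complex of free modules of finite rank. Since $\cO^H$ is Fredholm and the condition is local, $M\otimes^L_\cD\cO^H$ is Fredholm. Its underlying complex is $M\otimes^L_\cD\cO$.\\

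\textbf{Remark:} A coherent module need not have a good filtration. We recall examples of the following kind being attributed to Deligne, and claim no novelty for this one. Let $Y$ be an elliptic curve with a nonzero vector field $\partial$, and let $X=(\C^*/2^{\mathbb Z})\times Y$. Let $M$ be obtained from $\cD^2$ on $\C^*\times Y$ by descent along left multiplication by
$$ g=\begin{pmatrix}\partial&-1\\1&0\end{pmatrix}. $$
A coherent $\cO$-submodule of $M$ pulls back to a coherent $N\subset\cD^2$. Near one point, $N$ consists of operators of order at most some $k$. By the identity theorem this holds everywhere. By descent it holds for all $g^mN$, $m\in\mathbb Z$. But $g^m+g^{-m}$ is a scalar polynomial of degree $m$ in $\partial$. Hence $N=0$.\\

We now define $\sigma(M)$ without using a filtration. Let $K^\cO$, $K^\cD$ and $K^\infty$ be the sheafifications of the presheaves that send $U$ to the K-theory of holomorphic vector bundles, of perfect complexes of right $\cD$-modules, and of smooth vector bundles on $U$. Bundles have bounded rank and are taken with the split exact structure. As $K$ commutes with filtered colimits, the stalks are $K(\cO_x)$, $K(\cD_x)$ and $K(C^\infty_x)$.

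\begin{prop}
1. The functor $E\mapsto E\otimes_\cO\cD$ induces an equivalence $K^\cO\to K^\cD$.\\
2. The map $K(C^\infty(X))\to\Gamma(X,K^\infty)$ is an equivalence. Thus $\pi_0\Gamma(X,K^\infty)=KU^0(X)$.
\end{prop}

\begin{proof}
The ring $\cD_x$ is filtered, with degree zero part $\cO_x$ and associated graded ring $\cO_x[\xi_1,\dots,\xi_n]$. Both are regular Noetherian, and hence so is $\cD_x$. Quillen's theorem on filtered rings [Qui, \S6, Theorem 7] gives $K_i(\cO_x)\simeq K_i(\cD_x)$ for $i\ge0$. The negative groups vanish by regularity. This proves part 1.

Let $A=C^\infty(X)$. Each prime ideal of $A$ lies in the maximal ideal of exactly one point. This defines $p:\Spec A\to X$. For $U$ open, $p^{-1}(U)$ is the union of the principal open sets $\Spec A_\rho$ with $\rho\in C_c^\infty(U)$. So $p$ is continuous. By Zariski descent [TT, Theorem 8.1], $K$ defines a sheaf on $\Spec A$ with value $K(A_\rho)$ on $\Spec A_\rho$. Its direct image $p_*K$ has global sections $K(A)$.

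The sets $p^{-1}(U)$ with $x\in U$ and the sets $\Spec A_\rho$ with $\rho(x)\neq0$ are mutually cofinal. So the stalk of $p_*K$ at $x$ is the K-theory of the local ring of $A$ at $x$, which is $C^\infty_x$. The ring maps $C^\infty(U)\to A_\rho$, $\phi\mapsto(\phi\rho)/\rho$, induce a map $K^\infty\to p_*K$. It is an equivalence on stalks, and part 2 follows.
\end{proof}

\textbf{Definition:} $\sigma(M)$ is the image of the class of $M$ under
$$ \pi_0\Gamma(X,K^\cD)\simeq\pi_0\Gamma(X,K^\cO)\to\pi_0\Gamma(X,K^\infty)=KU^0(X). $$

This class is additive, and $\sigma(E\otimes_\cO\cD)$ is the topological class of the holomorphic bundle $E$.

\begin{thm}
Let $M$ be any bounded complex of right $\cD$-modules with coherent cohomology on a compact complex manifold $X$. Then
$$ [M\otimes^L_\cD\cO^H]=\sigma(M)\cap[\bar\partial_X]\in KU_0(X). $$
In particular, $M\otimes^L_\cD\cO$ has finite dimensional cohomology, and
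$$ \chi(X,M\otimes^L_\cD\cO)=\int_X\ch\sigma(M)\cdot\td_X. $$
\end{thm}

\begin{proof}
Since $\KK$ is a sheaf, the functor $M\mapsto M\otimes^L_\cD\cO^H$ and \eqref{main} give a map $b:K^\cD\to\KK$. Tensoring a smooth bundle with the symbol sequence of the Dolbeault complex is an additive functor to $\cE(U)$. With Proposition 3, it gives a map $c:K^\infty\to\KK$.

Let $E$ be a holomorphic bundle on $U$. Then $(E\otimes_\cO\cD)\otimes^L_\cD\cO^H=E^H$. By the Dolbeault lemma and Lemma 1, this is quasiisomorphic to $(-)^H$ of the Dolbeault complex of $E$, naturally in $E$ and $U$. Part 1 of Proposition 3 now shows that the square
$$\begin{CD}
K^\cO @>{\simeq}>> K^\cD\\
@VVV @VV{b}V\\
K^\infty @>{c}>> \KK
\end{CD}$$
of sheaves of spectra commutes. Hence $[M\otimes^L_\cD\cO^H]=c(\sigma(M))$. By Proposition 4, $\sigma(M)$ is the difference of the classes of two smooth vector bundles on $X$. By part 2 of Proposition 3, $c$ takes such a bundle $E$ to $[E]\cap[\bar\partial_X]$. This proves the first formula. The rest follows from Theorem 1 and the index formula for twisted Dolbeault operators [AS].
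\end{proof}

\subsection{Supertraces as integrals.}

We return to the question of [FLS] and [Ram]. Let $\omega_X$ be the dualizing complex of a space $X$, so that $\RG(U,\omega_X)$ is the dual of $\RG_c(U,\C)$. For $X$ compact, let $\int_X:H^0(X,\omega_X)\to\C$ be evaluation at $1$. On a complex manifold of dimension $n$, this is integration on $H^{2n}(X,\C)$. For a sheaf $\cA$ of $\C$-algebras, let $C_\bullet(\cA)$ be its sheafified Hochschild complex.

\begin{thm}
Let $F$ be a Cartan-Serre sheaf, or any Fredholm complex of nuclear sheaves, on a space $X$.\\
1. Let a sheaf of algebras $\cA$ act on $F$ by continuous chain maps. There is a morphism $\tr_F:C_\bullet(\cA)\to\omega_X$ in the derived category, compatible with restriction to open sets. If $X$ is compact and $\alpha\in\cA(X)$, then
$$ \str\big(\alpha\mid H^\bullet(X,F)\big)=\int_X\tr_F(\alpha). $$
2. Let $X$ be compact, let $f:X\to X$ be continuous, and let $\varphi:F\to f_*F$ be a continuous chain map. To each open and closed subset $Z$ of the fixed set $X^f$ there is attached a number $\ell_Z$. It is additive in $Z$ and depends only on the germ of $(F,f,\varphi)$ along $Z$. Moreover,
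$$ \str\big(\varphi\mid H^\bullet(X,F)\big)=\ell_{X^f}. $$
\end{thm}

\begin{proof}
{\it Step 1:} We work with sheaves of complexes of vector spaces and use Fact 4. Write $\Phi=\Phi_{F^H}$. Let $N$ be the kernel of $C_\bullet(B)\to C_\bullet(B/\mathcal L^1)$. It lies in homological degrees $\geq0$, and $H_0(N)=\mathcal L^1/[B,\mathcal L^1]$. So the operator trace defines a map $N\to\C$. By Lemma 1, $\Phi$ vanishes over $B/\mathcal L^1$. Every map on traces that it induces therefore lifts canonically to $N$, and so gives a map to $\C$.

If $X$ is compact, Lemma 2 gives $\Phi(\C_X)\simeq\RG(X,F)\otimes eB$, compatibly with endomorphisms. The operator $e$ has trace $1$. So the number attached in this way to an endomorphism of $\Phi(\C_X)$ is its supertrace on $H^\bullet(X,F)$.\\

{\it Step 2:} The action of $\cA(U)$ extends $\Phi$ to a functor
$$ D(\cA(U))\otimes_\C\Shv(U,D(\C))\to D(B). $$
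It is strongly continuous, because this can be tested after forgetting the action on the values of the right adjoint. Taking traces gives $C_\bullet(\cA(U))\otimes\RG_c(U,\C)\to\C$. Equivalently, we get maps $C_\bullet(\cA(U))\to\RG(U,\omega_X)$, natural in $U$. Let $\tr_F$ be their sheafification. For $X$ compact, evaluation at $1$ is induced by the functor sending $\C$ to $\C_X$. Part 1 now follows from Step 1.\\

{\it Step 3:} The trace of the endofunctor $\mathrm Rf_!=\mathrm Rf_*$ is $\RG(X^f,\C)$. The projection formula and $\varphi$ give a transformation $\Phi\circ\mathrm Rf_!\to\Phi$, and hence a map $\RG(X^f,\C)\to\C$. Let $\ell_Z$ be its value on the characteristic function of $Z$.

The sheaf $\C_X$, with its map to $\mathrm Rf_*\C_X$, defines an element of $H^0(X^f,\C)$. Taking the stalk at each fixed point shows that this element is the function $1$. The resulting endomorphism of $\Phi(\C_X)$ is the one induced by $\varphi$. So $\ell_{X^f}$ is the supertrace, by Step 1.

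Finally, let $j:U\to X$ be any open inclusion with $U\cap X^f=Z$. The endofunctor $j^*\mathrm Rf_!\,j_!$ has trace $\RG(Z,\C)$. The functor $j_!$ and the counit $j_!j^*\to\mathrm{id}$ induce its inclusion into $\RG(X^f,\C)$. So $\ell_Z$ can be computed from $\Phi\circ j_!$. This involves only $F|_U$ and the restrictions of $f$ and $\varphi$ to $U\cap f^{-1}(U)$.
\end{proof}

\textbf{Remark:} Let $F$ be a holomorphic vector bundle on any complex manifold, and let $\cA$ be its sheaf of differential operators. Part 1 gives a functional on $H^0_c(X,C_\bullet(\cA))$. Its value on a cycle supported in a disc does not change when the disc is placed in another manifold. This is the locality property at the centre of [Ram], obtained here for ordinary chains with no metric and no assumption of bounded geometry.

\end{document}
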